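\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FTP}{\mathrm{FTP}}
\newcommand{\btwo}[1]{b^{(2)}_{#1}}
\newcommand{\Dk}[1]{\mathcal D_{k#1}}
\newcommand{\DQ}[1]{\mathcal D_{\Q #1}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\Tor}{Tor}
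\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\coker}{coker}

\title{Dimension drop for locally indicable quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a locally indicable group of finite type whose top-degree $\ell^2$-Betti number is zero. We show that there is a finite set $F$ of nontrivial elements of $G$ such that $\cd_\Q(N)<\cd_\Q(G)$ for every normal subgroup $N$ that misses $F$ and has locally indicable quotient. Such a drop in dimension was previously known along residual chains with poly-$\Z$ quotients. In dimension two the subgroups $N$ are free, which answers questions of Fisher--Klinge and Fisher--S\'anchez-Peralta.

The method also applies to coherence: if an aspherical two-complex has non-positive immersions and vanishing second $\ell^2$-Betti number, then its fundamental group is coherent.
\end{abstract}

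\maketitle

\section{Introduction}

A group is \emph{locally indicable} if every nontrivial finitely generated subgroup of it maps onto $\Z$. This article is about the way the top-degree $\ell^2$-Betti number of such a group $G$ controls the cohomological dimension of its normal subgroups. Put $d=\cd_\Q(G)$. If $G$ has an amenable quotient whose kernel has dimension less than $d$, then $\btwo{d}(G)=0$ by a theorem of Gaboriau \cite[Th\'eor\`eme 6.6]{Gab02}.

For groups of finite type, converses have been found in successively larger classes. Fisher treated RFRS groups \cite{Fis24}. Fisher and Klinge proved that if $\btwo{d}(G)=0$, then the dimension eventually drops along every residual chain whose quotients are poly-$\Z$ and virtually nilpotent \cite[Theorem A]{FK24}. Fisher and S\'anchez-Peralta then removed virtual nilpotence \cite{FSP26}. The last two proofs write a coinduced module as a sum of modules of power series, one for each choice of signs along a normal series of the quotient, and this step uses that the quotient is polycyclic. Both papers ask whether, at least in dimension two, more general locally indicable quotients can be allowed.

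\subsection{The main results}

We show that all locally indicable quotients can be allowed, in every dimension. Moreover, the residual chain can be replaced by a single finite set.

\begin{mainthm}\label{thm:A}
Let $G$ be a locally indicable group of type $\FP(\Q)$ with $\cd_\Q(G)=d$ and $\btwo{d}(G)=0$. There is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $\cd_\Q(N)<d$ for every normal subgroup $N$ with $N\cap F=\varnothing$ and $G/N$ locally indicable.
\end{mainthm}

By a \emph{residual chain} we mean a descending sequence of normal subgroups with trivial intersection. When the quotients are amenable, Theorem~\ref{thm:A} becomes a characterisation.

\begin{maincor}\label{cor:B}
Let $G$ be of type $\FP(\Q)$ with $\cd_\Q(G)=d$, and let $(N_i)$ be a residual chain such that each $G/N_i$ is locally indicable and amenable. Then $\btwo{d}(G)=0$ if and only if $\cd_\Q(N_i)<d$ for all large $i$.
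\end{maincor}

This applies, for example, to the rational derived series of a residually rationally solvable group, whose quotients need not be polycyclic.

\begin{rem}
Theorem~\ref{thm:main} is more general than Theorem~\ref{thm:A}. It holds over any field $k$ for which $kG$ has a Hughes-free division ring, and it needs finite generation only in the top degree of a resolution. It covers all convex subgroups of Conradian orders, normal or not. It also applies when $b=\btwo{d}(G)$ is nonzero, and then gives a resolution whose top term is $(kG)^b$.
\end{rem}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented.

\begin{maincor}\label{cor:C}
Let $G$ be a finitely generated group with $\cd_\Q(G)\leqslant 2$ and $\btwo{2}(G)=0$.
\begin{enumerate}
\item If $(N_i)$ is a residual chain with locally indicable quotients, then $N_i$ is free for all large $i$.
\item If $G$ is residually (locally indicable and elementary amenable), then $G$ is coherent.
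\end{enumerate}
\end{maincor}

Let $\mathcal C$ be a class of locally indicable groups. By (1), such a group $G$ is free-by-$\mathcal C$ as soon as it has a residual chain with quotients in $\mathcal C$. A chain of this kind exists if $G$ is residually $\mathcal C$ and $\mathcal C$ is closed under subgroups and finite products. With residual properties understood through chains, as they are in \cite{FSP26}, this answers \cite[Question 1.3]{FSP26} and the first question of \cite[Section 7]{FK24}. The one-relator case is due to Linton \cite{Lin24}, and the case of limit groups to Kochloukova \cite{Koc10}.

\subsection{Coherence without residual properties}

Theorem~\ref{thm:A} concerns approximations of $G$ by its quotients. The proof also works for approximations by groups that map onto $G$. In dimension two it shows that these must stabilise.

\begin{mainthm}\label{thm:D}
Let $G_1\to G_2\to\cdots$ be epimorphisms of finitely generated locally indicable groups, with direct limit $G$. If $\cd_\Q(G)\leqslant 2$ and $\btwo{2}(G)=0$, then $G_i\to G$ is an isomorphism for all large $i$.
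\end{mainthm}

A two-complex $X$ has \emph{non-positive immersions} if every finite connected complex $Y$ that immerses combinatorially in $X$ has $\chi(Y)\leqslant 0$ or $\pi_1(Y)=1$. Wise conjectured that this property implies coherence, and that so does the vanishing of the second $\ell^2$-Betti number \cite{Wis20,Wis22}. For locally indicable groups, Jaikin-Zapirain and Linton showed that either hypothesis forces finitely generated subgroups to be of type $\FP_2$ \cite{JZL25}. We obtain finite presentability when both hold.

\begin{maincor}\label{cor:E}
If $X$ is an aspherical two-complex with non-positive immersions and $\btwo{2}(\pi_1(X))=0$, then $\pi_1(X)$ is coherent.
\end{maincor}

\subsection{Power series and pairs of opposite orders}

By a theorem of Gr\"ater \cite{Gra20}, the Linnell division ring of $G$ acts on the space of series that have well-ordered support for a given Conradian order. We prove that each element of the division ring preserves the series with finitely many terms in each coset of $N$, provided that $N$ is convex and misses a certain finite set (Theorem~\ref{thm:stable}). The model for this statement is Okun and Schreve's description of the division ring by inductive rings \cite[Theorem 5.1]{OS24}, which builds on Kielak's work \cite{Kie20b}. The proof is an induction on the complexity of rational expressions. That technique goes back to Hughes \cite{Hug70}, Dubrovin, and Dicks--Herbera--S\'anchez \cite{DHS04}, and it is central to \cite{Gra20,JZLA20}.

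The second ingredient replaces the decomposition of the coinduced module. A set that is well-ordered both by an order and by its reverse is finite, and this suffices to splice two power series inverses of the top boundary map into a genuine splitting. On its own, the argument gives the following criterion.

\begin{mainthm}\label{thm:F}
Let $R$ be a ring, let $G$ be of type $\FP(R)$ with $\cd_R(G)=d\geqslant1$, and let $\prec$ be a bi-invariant order on a quotient $Q=G/N$. If $\Ho^d(G;-)$ vanishes on the two Malcev--Neumann rings $RN*_\prec Q$ and $RN*_\succ Q$, then $\cd_R(N)<d$.
\end{mainthm}

This should be compared with \cite[Theorem 3.5]{Fis24}, which deals with real characters, and with \cite[Theorem F]{FK24}, which deals with nilpotent quotients and assumes vanishing for $2^n$ Novikov rings.

\section{Preliminaries}

Throughout, $k$ is a field and a \emph{character} is a homomorphism to $\R$. Resolutions consist of right modules, and matrices act on columns from the left.

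\subsection{Conradian orders}

Let $\prec$ be a left-invariant total order on a group $G$. Its convex subgroups form a chain that is closed under unions and intersections. If $C$ is convex, then $G/C$ inherits a $G$-invariant total order. We say that $\prec$ is \emph{Conradian} if, for any two consecutive convex subgroups $B'<B$, the subgroup $B'$ is normal in $B$ and $B/B'$ embeds in $\R$ as an ordered group. By theorems of Conrad and Brodski\u{\i}, a group has a Conradian order if and only if it is locally indicable; see \cite[Section 2]{Gra20}.

The reverse of a Conradian order is Conradian. If $N$ and $G/N$ are locally indicable, then combining Conradian orders on them lexicographically gives a Conradian order on $G$ for which $N$ is convex. Conversely, a Conradian order induces a Conradian order on the quotient by any convex normal subgroup. Local indicability passes to subgroups, extensions, direct products and direct limits.

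Let $C$ be convex, let $H\leqslant G$ and let $x\in G$. A character $\varphi$ of $H$ is \emph{adapted to $xC$} if $hxC\succ xC$ whenever $\varphi(h)>0$.

\begin{lem}\label{lem:adapted}
Suppose that $\prec$ is Conradian. If $H$ is finitely generated and not contained in $xCx\inv$, then some nonzero character of $H$ is adapted to $xC$.
\end{lem}
\begin{proof}
Replacing $H$ by $x\inv Hx$, we may take $x=1$. Let $B$ be the smallest convex subgroup containing $H$, and let $B'$ be the union of the convex subgroups that do not contain $H$. Then $C\leqslant B'$, and $H\not\leqslant B'$ by finite generation. Thus $B'<B$ are consecutive, and the composite $H\to B/B'\to\R$ is as required.
\end{proof}

\subsection{Finiteness properties}\label{subsec:fin}

Let $R$ be a ring and let $d\geqslant 1$. Following \cite{FK24}, we say that $G$ is of \emph{type $\FTP_d(R)$} if there is a projective resolution
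\[
0\to P_d\xrightarrow{\ \partial\ } P_{d-1}\to\cdots\to P_0\to R\to 0
\]
with $P_d$ finitely generated. This holds if $G$ is of type $\FP_d(R)$ and $\cd_R(G)\leqslant d$.

After adding the same finitely generated projective module to $P_d$ and $P_{d-1}$, we may assume that $P_d=(RG)^m$. Embed $P_{d-1}$ as a direct summand of a free module. The image of $P_d$ lies in the span of finitely many basis vectors, so $\partial$ is given by a matrix $A\colon (RG)^m\to (RG)^n$. We call $A$ a \emph{top matrix} of $G$. For a left module $M$, the group $\Ho_d(G;M)$ is the kernel of $A$ on $M^m$.

Let $C\leqslant G$ and let $P'\leqslant P_d$ be an $RG$-submodule. If $A|_{P'}$ has an $RC$-linear left inverse, then so does $\partial|_{P'}$, and therefore $P_{d-1}/\partial P'$ is projective over $RC$. When $P'=P_d$, this gives $\cd_R(C)<d$.

\subsection{Hughes-free division rings}

Let $G$ be locally indicable, and let $\mathcal D$ be a division ring that contains $kG$ and is generated by it. For $H\leqslant G$, write $\Dk{H}$ for the division subring generated by $kH$. The ring $\mathcal D$ is \emph{Hughes-free} if, whenever $H$ is finitely generated and $H/K=\langle tK\rangle\cong\Z$, the powers of $t$ are linearly independent over $\Dk{K}$. Such a ring is unique up to isomorphism over $kG$ \cite{Hug70}, and we denote it by $\Dk{G}$. It exists if $k$ has characteristic zero \cite{JZLA20}. It exists for every $k$ if $G$ is residually (locally indicable and amenable) \cite[Corollary 1.3]{JZ21}. We put
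\[
\btwo{n}(G;k)=\dim_{\Dk{G}}\Ho_n(G;\Dk{G}).
\]
For $k=\Q$ this is the usual $\ell^2$-Betti number $\btwo{n}(G)$ \cite{JZLA20}.

Given a left-invariant order $\prec$ on $G$, let $k((G))$ be the vector space of series $\sum_g\lambda_g g$ with well-ordered support. It is a $kG$-module under left multiplication.

\begin{thm}[{Gr\"ater \cite[Theorem 8.1 and Corollary 8.3]{Gra20}}]\label{thm:grater}
Let $G$ be a locally indicable group such that $\Dk{G}$ exists.
\begin{enumerate}
\item For every $H\leqslant G$, the multiplication map $kG\otimes_{kH}\Dk{H}\to\Dk{G}$ is injective.
\item For every Conradian order on $G$, the action of $kG$ on $k((G))$ extends to an action of $\Dk{G}$ by $k$-linear maps.
\end{enumerate}
\end{thm}

By (1), if $K$ is normal in $H\leqslant G$, then $\Dk{K}$ and $H$ generate a crossed product $\Dk{K}*H/K$. If $H/K$ is amenable, then this is an Ore domain by Tamari's theorem (see \cite{Kie20a}), and its ring of fractions is $\Dk{H}$. This gives the following standard form of Gaboriau's theorem; compare \cite[Section 3]{FK24}.

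\begin{lem}\label{lem:amenable}
Let $G/N$ be amenable and let $M$ be a right $kG$-module. If $\Tor_n^{kN}(M,\Dk{N})=0$, then $\Tor_n^{kG}(M,\Dk{G})=0$.
\end{lem}
\begin{proof}
Put $S=\Dk{N}*G/N\cong kG\otimes_{kN}\Dk{N}$. Shapiro's Lemma gives $\Tor_n^{kG}(M,S)=0$, and the Ore localisation $\Dk{G}$ is flat over $S$.
\end{proof}

\section{Initial forms and complexity}

In this section and the next, $G$ is a locally indicable group such that $\Dk{G}$ exists.

\subsection{Initial forms}

Let $\varphi$ be a character of a subgroup $H\leqslant G$, with kernel $K$. The elements of $h\Dk{K}$, for $h\in H$, are called \emph{homogeneous of degree $\varphi(h)$}. The crossed product $\Dk{K}*H/K$ lies in the Malcev--Neumann division ring associated with the ordered group $H/K\leqslant\R$, and hence so does its ring of fractions $\Dk{H}$. Thus each $f\in\Dk{H}$ has an expansion $\sum_{r\in\R}f_r$ with well-ordered support, where the \emph{component} $f_r\in\Dk{H}$ is zero or homogeneous of degree $r$. For $f\neq0$, the \emph{initial form} $\init_\varphi(f)$ is the nonzero component of least degree.

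The map $\init_\varphi$ is multiplicative. A component of $ff'$ is a finite sum of products $f_rf'_s$. By the geometric series formula, a component of $f\inv$ lies in the ring generated by $\init_\varphi(f)\inv$ and the components of $f$.

The next lemma is the usual Newton polytope argument, as in \cite{Kie20a}.

\begin{lem}\label{lem:finite}
An element $f\in\Dk{H}^\times$ has only finitely many initial forms as $\varphi$ ranges over the characters of $H$.
\end{lem}
\begin{proof}
Let $L$ be the intersection of the kernels of all characters of $H$. Since $H/L$ is Abelian, we can write
\begin{equation}\label{eq:ore}
f=\Big(\sum_{a\in I}g_ap_a\Big)\Big(\sum_{b\in J}h_bq_b\Big)\inv .
\end{equation}
Here $I$ and $J$ are finite, $p_a,q_b\in\Dk{L}^\times$, and each of the families $(g_a)$ and $(h_b)$ consists of elements of distinct cosets of $L$ in $H$. Let $I_\varphi\subseteq I$ and $J_\varphi\subseteq J$ be the sets of indices at which $\varphi(g_a)$ and $\varphi(h_b)$ are least. Nonempty subsums in \eqref{eq:ore} are nonzero by Theorem~\ref{thm:grater}(1), so
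\begin{equation}\label{eq:init}
\init_\varphi(f)=\Big(\sum_{a\in I_\varphi}g_ap_a\Big)\Big(\sum_{b\in J_\varphi}h_bq_b\Big)\inv .
\end{equation}
There are finitely many possibilities for $(I_\varphi,J_\varphi)$.
\end{proof}

\subsection{An induction principle}

We use a variant of the complexity of \cite{DHS04}, and give the details because they are short.

Write $\oplus$ for the natural (Hessenberg) sum of ordinals. It is strictly increasing in each variable, and the ordinals below $\omega^\gamma$ are closed under it. Let $\alpha\mapsto\varepsilon_\alpha$ enumerate the solutions of $\omega^\gamma=\gamma$ in increasing order, and note that $\varepsilon_\alpha\geqslant\alpha$.

\begin{defn}
\emph{Terms} $t$, their \emph{values} $[t]\in\Dk{G}$ and their \emph{weights} $w(t)$ are defined recursively.
\begin{enumerate}
\item Each $\lambda\in k$ is a term, of value $\lambda$ and weight $1$.
\item If $s,t$ are terms and $g\in G$, then $s+gt$ is a term, of value $[s]+g[t]$ and weight $w(s)\oplus w(t)$.
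\item If $s,t$ are terms, then $st$ is a term, of value $[s][t]$ and weight $\omega^{w(s)\oplus w(t)}$.
\item If $t$ is a term and $[t]\neq0$, then $t\inv$ is a term, of value $[t]\inv$ and weight $\varepsilon_{w(t)+1}$.
\end{enumerate}
The \emph{letters} of a term are the elements $g$ introduced by rule (2) during its construction.
\end{defn}

A proper subterm of $t$ has smaller weight than $t$. Conjugating all letters of $t$ by $g$ produces a term of the same weight with value $g[t]g\inv$. It follows that the elements $g[t]$ form a division ring containing $kG$, which must be $\Dk{G}$. Define the \emph{complexity} $c(f)$ to be the least weight of a term $t$ with $f\in G[t]$. The same observation gives
\begin{gather*}
c(gf)=c(f),\qquad c(f+f')\leqslant c(f)\oplus c(f'),\\
c(ff')\leqslant\omega^{c(f)\oplus c(f')},\qquad c(f\inv)\leqslant\varepsilon_{c(f)+1}.
\end{gather*}
In particular, the elements of complexity less than $\varepsilon_\alpha$ form a subring.

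\begin{lem}\label{lem:complexity}
Let $H$ contain the letters of a term $t$, and let $\varphi$ be a character of $H$. Every component of $[t]$ has complexity at most $w(t)$. The inequality is strict if $\varphi$ is nonzero on some letter of $t$.
\end{lem}
\begin{proof}
We induct on the construction of $t$. If $\varphi$ vanishes on all letters, then $[t]$ is homogeneous of degree $0$ and the claim is clear. Assume that it does not.

Suppose that $t=s_1+gs_2$, so that $[t]_r=[s_1]_r+g[s_2]_{r-\varphi(g)}$. If $\varphi$ is nonzero on a letter of $s_1$ or $s_2$, then induction and the strict monotonicity of $\oplus$ give $c([t]_r)<w(t)$. Otherwise $\varphi(g)\neq0$, and each component of $[t]$ is one of $[s_1]$, $g[s_2]$ and $0$. All three have complexity less than $w(t)$.

Suppose that $t=s_1s_2$, and put $\gamma=w(s_1)\oplus w(s_2)$. By induction, a product of a component of $[s_1]$ and a component of $[s_2]$ has complexity at most $\omega^\beta$ for some $\beta<\gamma$. A finite sum of such products has complexity less than $\omega^\gamma=w(t)$.

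Finally, suppose that $t=s\inv$. By induction, the components of $[s]$ have complexity less than $w(s)$, so $c(\init_\varphi([s])\inv)\leqslant\varepsilon_{w(s)}$. All these elements lie in the ring of elements of complexity less than $\varepsilon_{w(s)+1}=w(t)$. Hence so do the components of $[t]$.
\end{proof}

\begin{prop}\label{prop:induction}
Let $\mathcal P$ be a subgroup of $\Dk{G}^\times$ containing $k^\times G$. Suppose that the following holds for every nontrivial finitely generated $H\leqslant G$ and every $f\in\Dk{H}^\times$: if $f$ is a sum of two elements of $\mathcal P$, and $\init_\varphi(f)\in\mathcal P$ for every nonzero character $\varphi$ of $H$, then $f\in\mathcal P$. Then $\mathcal P=\Dk{G}^\times$.
\end{prop}
\begin{proof}
Otherwise, choose $f\in\Dk{G}^\times\smallsetminus\mathcal P$ of least complexity. After multiplying by an element of $G$, we have $f=[t]$ with $w(t)=c(f)$. The nonzero values of proper subterms of $t$ lie in $\mathcal P$. Since $f\notin\mathcal P$, the term $t$ must have the form $s_1+gs_2$ with $[s_1],[s_2]\neq0$. Thus $f$ is a sum of two elements of $\mathcal P$.

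Let $H$ be generated by the letters of $t$. It is nontrivial because $f\notin k$. A nonzero character $\varphi$ of $H$ is nonzero on some letter, so $c(\init_\varphi(f))<c(f)$ by Lemma~\ref{lem:complexity}. Hence $\init_\varphi(f)\in\mathcal P$, and the hypothesis gives the contradiction $f\in\mathcal P$.
\end{proof}

\section{Power series and convex subgroups}

Let $\prec$ be a Conradian order on $G$ and let $C$ be a convex subgroup. By Theorem~\ref{thm:grater}, $V=k((G))$ is a $\Dk{G}$-module. Let $V_C\subseteq V$ consist of the series whose support meets every coset $gC$ in a finite set.

\begin{defn}
An element $f\in\Dk{G}^\times$ is \emph{$(\prec,C)$-stable} if $fV_C=V_C$.
\end{defn}

The stable elements form a group containing $k^\times G$. For $X\subseteq G$, let $\pi_X\colon V\to V$ delete the terms outside $X$. This map preserves $V_C$. If $HX=X$, then $\pi_X$ commutes with $\Dk{H}$, because the elements of $\Dk{G}$ that commute with $\pi_X$ form a division subring containing $kH$.

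\begin{lem}\label{lem:criterion}
Let $H\leqslant G$, and let $f\in\Dk{H}^\times$ satisfy $fV_C\subseteq V_C$. Suppose that for each $x\in G$ there is a character $\varphi$ of $H$, adapted to $xC$, such that $\init_\varphi(f)$ is $(\prec,C)$-stable. Then $f$ is $(\prec,C)$-stable.
\end{lem}
\begin{proof}
Let $y\in V$ satisfy $fy\in V_C$. We must show that $y\in V_C$. Membership of $V_C$ can be tested on each double coset $O=HxC$ separately, and $\pi_O$ commutes with $f$. We may therefore assume that $y$ is supported in one such $O$. Let $\varphi$ be the character provided for $x$, and let $K=\ker\varphi$.

For $r\in\R$, put $O_r=\varphi\inv(r)xC$. If $\varphi(h)<\varphi(h')$, then $hxC\prec h'xC$, since $\varphi$ is adapted. So the sets $O_r$ partition $O$, and $O_r$ lies entirely below $O_s$ when $r<s$. For a nonzero $z\in V$ supported in $O$, write $z_r=\pi_{O_r}z$. The set of $r$ with $z_r\neq0$ is well-ordered, and we let $\init(z)$ be the first nonzero $z_r$. We claim that
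\begin{equation}\label{eq:lead}
\init(fz)=\init_\varphi(f)\init(z).
\end{equation}
We have $hO_r=O_{r+\varphi(h)}$ for $h\in H$, and $\Dk{K}$ commutes with each $\pi_{O_r}$. Hence $(az)_{r+s}=az_r$ whenever $a$ is homogeneous of degree $s$. Since nonzero elements of $\Dk{G}$ act injectively, it follows that $\init(pz)=\init_\varphi(p)\init(z)$ for every nonzero $p\in\Dk{K}*H/K$. Now write $f=pq\inv$ with $p,q$ in this crossed product. The series $q\inv z$ is supported in $O$, and applying the last equality to it, once with $p$ and once with $q$, proves \eqref{eq:lead}.

Suppose that $y\notin V_C$, and let $r$ be least such that $y_r\notin V_C$. The series $y'=\sum_{s<r}y_s$ belongs to $V_C$, and so $f(y-y')\in V_C$. By \eqref{eq:lead},
\[
\init_\varphi(f)\,y_r=\init\big(f(y-y')\big)\in V_C.
\]
As $\init_\varphi(f)$ is stable, we get $y_r\in V_C$, a contradiction.
\end{proof}

We say that a subgroup \emph{avoids} a set $F$ if none of its conjugates meets $F$.

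\begin{thm}\label{thm:stable}
For every $f\in\Dk{G}^\times$ there is a finite set $F\subseteq G\smallsetminus\{1\}$ such that $f$ is $(\prec,C)$-stable for every Conradian order $\prec$ on $G$ and every $\prec$-convex subgroup $C$ that avoids $F$.
\end{thm}
\begin{proof}
The elements for which such a set exists form a group $\mathcal P$ containing $k^\times G$. We check the hypothesis of Proposition~\ref{prop:induction}. Let $H$ be nontrivial and finitely generated. Let $f=f'+f''\in\Dk{H}^\times$, where $f'$, $f''$ and all $\init_\varphi(f)$ with $\varphi\neq0$ lie in $\mathcal P$. By Lemma~\ref{lem:finite}, this is a finite list of elements. Let $F$ be the union of their finite sets, together with one nontrivial element of $H$.

Suppose that $C$ is convex for a Conradian order $\prec$ and avoids $F$. Then $fV_C\subseteq f'V_C+f''V_C=V_C$. No conjugate $xCx\inv$ contains $H$, so Lemma~\ref{lem:adapted} provides a nonzero character $\varphi$ adapted to $xC$. The element $\init_\varphi(f)$ is stable by the choice of $F$. Lemma~\ref{lem:criterion} now shows that $f$ is stable.
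\end{proof}

\section{Cohomological dimension of convex subgroups}

\subsection{Splicing two inverses}

In this subsection $R$ is any ring, $G$ is any group, and $C$ is a subgroup such that $G/C$ has a $G$-invariant total order. Consider the formal sums $\sum_g r_gg$, with $r_g\in R$, that have finitely many nonzero terms in each coset $gC$. They form an $(RG,RC)$-bimodule. The \emph{coset support} of such a sum, or of a vector of such sums, is the set of cosets containing a nonzero term.

Let $W^+$ and $W^-$ be the sub-bimodules of sums whose coset support is well-ordered by the given order and by its reverse, respectively. For $X\subseteq G/C$, let $\pi_X$ delete the terms in cosets outside $X$. This map is right $RC$-linear.

\begin{prop}\label{prop:splice}
Let $A\colon(RG)^m\to(RG)^n$ be a matrix over $RG$. Suppose that there are right $RC$-linear maps $L^\pm\colon(RG)^n\to(W^\pm)^m$ such that $L^\pm Av=v$ for all $v\in(RG)^m$. Then $A$ has a right $RC$-linear left inverse $(RG)^n\to(RG)^m$.
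\end{prop}
\begin{proof}
Let $H$ be the countable subgroup generated by the supports of the entries of $A$. The $H$-orbits $O\subseteq G/C$ give decompositions of $(RG)^m$ and $(RG)^n$ into the summands $\pi_O(RG)^m$ and $\pi_O(RG)^n$, and $A$ respects them. It is enough to define the left inverse on each $\pi_O(RG)^n$. This is a free $RC$-module with a countable basis $e_1,e_2,\dots$.

Let $U_j^\pm$ be the coset support of $L^\pm e_j$. Each intersection $U_j^+\cap U_i^-$ is well-ordered in both directions, and is therefore finite. Put
\[
X=\bigcup_j\Big(U_j^+\smallsetminus\bigcup_{i\leqslant j}U_i^-\Big),\qquad Y=(G/C)\smallsetminus X.
\]
The sets
\[
U_j^+\cap Y\subseteq\bigcup_{i\leqslant j}(U_j^+\cap U_i^-)
\qquad\text{and}\qquad
U_i^-\cap X\subseteq\bigcup_{j<i}(U_j^+\cap U_i^-)
\]
are finite. Hence the $RC$-linear map $L=\pi_YL^++\pi_XL^-$ sends every $e_j$ into $(RG)^m$. For $v\in\pi_O(RG)^m$ we have $LAv=\pi_Yv+\pi_Xv=v$.
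\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:F})]
We only use that $G$ is of type $\FTP_d(R)$. Let $A$ be a top matrix and take $C=N$. The modules $W^\pm$ are the two Malcev--Neumann rings, and in particular they are right $RG$-modules. The vanishing of $\Ho^d(G;W^\pm)$ means that every $RG$-linear map $P_d\to W^\pm$ factors through $\partial$, and hence through $A$. Applying this to the $m$ coordinate maps of $P_d=(RG)^m$ gives maps $L^\pm$ as in Proposition~\ref{prop:splice}. Thus $A$ splits over $RN$, and $\cd_R(N)<d$.
\end{proof}

\subsection{Dimension drop}

\begin{thm}\label{thm:main}
Let $G$ be a locally indicable group of type $\FTP_d(k)$ such that $\Dk{G}$ exists, and let $b=\btwo{d}(G;k)$. There are a finite set $F\subseteq G\smallsetminus\{1\}$ and an exact sequence of $kG$-modules
\[
0\to(kG)^b\to M_{d-1}\to\cdots\to M_0\to k\to0
\]
with the following property. If a subgroup $C$ is convex for some Conradian order on $G$ and avoids $F$, then every $M_j$ is projective over $kC$. In particular, if $b=0$, then $\cd_k(C)<d$ for every such $C$.
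\end{thm}
\begin{proof}
Let $A\colon(kG)^m\to(kG)^n$ be a top matrix. Its rank over $\Dk{G}$ is $r=m-b$, so it has an $r\times r$ submatrix $B$ that is invertible over $\Dk{G}$. Let $P'\leqslant P_d$ be spanned by the basis vectors that index the columns of $B$. Put $M_{d-1}=P_{d-1}/\partial P'$, and put $M_j=P_j$ for $j<d-1$. Since $P_d/P'\cong(kG)^b$, we obtain an exact sequence of the stated form.

Let $F$ be the union of the sets that Theorem~\ref{thm:stable} attaches to the nonzero entries of $B\inv$. Suppose that $C$ is convex for a Conradian order $\prec$ and avoids $F$. The spaces $V_C$ for $\prec$ and for its reverse are exactly $W^+$ and $W^-$. Both $B$ and $B\inv$ preserve them, so $B$ acts bijectively on $(W^+)^r$ and on $(W^-)^r$. These two bijections are right $kC$-linear, and hence so are their inverses. By Proposition~\ref{prop:splice}, the map $B\colon(kG)^r\to(kG)^r$ has a $kC$-linear left inverse. The same is then true of $A|_{P'}$, so $M_{d-1}$ is projective over $kC$ by Section~\ref{subsec:fin}.
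\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:A})]
The hypothesis $\btwo{d}(G)=0$ forces $d\geqslant1$. Take the set $F$ of Theorem~\ref{thm:main} with $k=\Q$. A normal subgroup with locally indicable quotient is convex for some Conradian order, and it avoids $F$ if it is disjoint from $F$.
\end{proof}

The case $k=\Q$ of the next result gives Corollary~\ref{cor:B}.

\begin{cor}\label{cor:chain}
Let $G$ be of type $\FTP_d(k)$, and let $(N_i)$ be a residual chain with locally indicable amenable quotients. The following are equivalent:
\begin{enumerate}
\item $\btwo{d}(G;k)=0$;
\item $\cd_k(N_i)<d$ for all large $i$;
\item $\hd_k(N_i)<d$ for some $i$.
\end{enumerate}
\end{cor}
\begin{proof}
The group $G$ is locally indicable and $\Dk{G}$ exists. The chain eventually misses any finite subset of $G\smallsetminus\{1\}$, so (1) implies (2) by Theorem~\ref{thm:main}. Clearly (2) implies (3). Lemma~\ref{lem:amenable} with $M=k$ shows that (3) implies (1).
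\end{proof}

\begin{rem}
If $C$ is normal with amenable quotient, then the rank $b$ in Theorem~\ref{thm:main} is optimal. Indeed, by Lemma~\ref{lem:amenable}, any resolution of $k$ by $kG$-modules that are projective over $kC$ computes $\Ho_*(G;\Dk{G})$. A free top term must therefore have rank at least $\btwo{d}(G;k)$.
\end{rem}

\section{Groups of dimension two}

In this section $k=\Q$. Call a group \emph{homologically coherent} if its finitely generated subgroups are of type $\FP_2(\Q)$. We need the following results.

\begin{thm}[{Jaikin-Zapirain--Linton \cite[Section 3]{JZL25}}]\label{thm:JZL}
Let $G$ be locally indicable with $\cd_\Q(G)\leqslant2$ and $\btwo{2}(G)=0$. Then $G$ is homologically coherent, and $\btwo{2}(H)=0$ for all $H\leqslant G$.
\end{thm}

\begin{thm}[Stallings--Swan \cite{Swa69}]\label{thm:swan}
A torsion-free group $N$ with $\cd_\Q(N)\leqslant1$ is free.
\end{thm}

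\begin{thm}[Howie--Schneebeli \cite{HS83}]\label{thm:HS}
Let $N$ be locally indicable, and let $\alpha$ be a homomorphism of projective $\Q N$-modules. If $\alpha\otimes_{\Q N}\Q$ is injective, then so is $\alpha$.
\end{thm}

\subsection{Free kernels}

\begin{proof}[Proof (of Corollary~\ref{cor:C})]
In both parts $G$ is locally indicable, so it is of type $\FTP_2(\Q)$ by Theorem~\ref{thm:JZL}. Part (1) follows from Theorems~\ref{thm:main} and~\ref{thm:swan}.

For (2) we extend the induction used in \cite{JZL25,FK24}. The class of locally indicable elementary amenable groups is closed under subgroups and finite products. So by (1), $G$ has an elementary amenable quotient with free kernel. Let $\mathcal X$ be the class of groups $Q$ with the following property: every homologically coherent group that has a homomorphism to $Q$ with coherent kernel is coherent. It suffices to show that $\mathcal X$ contains all elementary amenable groups.

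The class $\mathcal X$ contains the finite groups and is closed under extensions and directed unions. A group of type $\FP_2(\Q)$ that maps onto $\Z$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of the kernel \cite[Theorem A]{BS78}. If the kernel is coherent, then the group is finitely presented. Thus $\Z\in\mathcal X$, and so $\mathcal X$ contains all Abelian groups. Every elementary amenable group is built from finite and Abelian groups by extensions and directed unions \cite{Cho80}, so we are done.
\end{proof}

\subsection{Direct limits}

Let $G_1\to G_2\to\cdots$ be epimorphisms of locally indicable groups. Their direct limit $G$ is locally indicable. Put $N_i=\ker(G_i\to G)$, and for $H\leqslant G$ let $H_i$ be the preimage of $H$ in $G_i$. Given a matrix $A$ over $\Q G$, choose a lift to $\Q G_1$ and let $A_i$ be its image over $\Q G_i$. Any two lifts give the same $A_i$ for large $i$. Fix a non-principal ultrafilter on the set of indices; ``almost all'' will refer to it.

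\begin{prop}\label{prop:limit}
If a matrix $A$ over $\Q G$ is injective over $\DQ{G}$, then $A_i$ has a $\Q N_i$-linear left inverse for almost all $i$.
\end{prop}
\begin{proof}
Lifting embeds $\Q G$ in the ultraproduct of the division rings $\DQ{G_i}$. For $H\leqslant G$, the division subring generated by $\Q H$ lies in the ultraproduct of the rings $\DQ{H_i}$. By Theorem~\ref{thm:grater}(1) for the groups $G_i$, elements of distinct cosets of $H$ are linearly independent over this subring. Hence $\Q G$ generates a Hughes-free division ring, which we identify with $\DQ{G}$ by uniqueness. (This is an algebraic form of the L\"uck approximation theorem of \cite{JZLA20}.) For each $f\in\DQ{G}$, fix a representing sequence $(f^{(i)})$.

Let $\mathcal P$ be the set of $f\in\DQ{G}^\times$ such that, for almost all $i$, the element $f^{(i)}$ is $(\prec,N_i)$-stable for every Conradian order $\prec$ on $G_i$ in which $N_i$ is convex. This is a group containing $\Q^\times G$. We check the hypothesis of Proposition~\ref{prop:induction}.

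Let $H\leqslant G$ be nontrivial and finitely generated. Let $f=f'+f''\in\DQ{H}^\times$, where $f'$, $f''$ and all $\init_\varphi(f)$ with $\varphi\neq0$ lie in $\mathcal P$. Write $f$ in the form \eqref{eq:ore}. For almost all $i$, the element $f^{(i)}$ is given by the corresponding expression, with coefficients in $\DQ{L_i}^\times$ and with lifts of the elements $g_a$ and $h_b$.

Let $\varphi_i$ denote the pullback to $H_i$ of a character $\varphi$ of $H$. Then $\init_{\varphi_i}(f^{(i)})$ is given by the lift of formula \eqref{eq:init}, with the same index sets $I_\varphi$ and $J_\varphi$. There are only finitely many of these formulae. So for almost all $i$ we have
\[
\init_{\varphi_i}(f^{(i)})=(\init_\varphi(f))^{(i)}\qquad\text{for all characters $\varphi$ of $H$ at once.}
\]
We may also assume that $f^{(i)}=f'^{(i)}+f''^{(i)}$, and that these two summands and the above initial forms with $\varphi\neq0$ are stable for all the orders in question.

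Fix such an $i$ and such an order on $G_i$. It induces a Conradian order on $G$. Given $x\in G_i$, Lemma~\ref{lem:adapted}, applied in $G$ with $C=1$, provides a nonzero character $\varphi$ of $H$ adapted to the image of $x$. Then $\varphi_i$ is adapted to $xN_i$. Lemma~\ref{lem:criterion}, applied in $G_i$ to the subgroup $H_i$, shows that $f^{(i)}$ is stable. Thus $f\in\mathcal P$, and we conclude that $\mathcal P=\DQ{G}^\times$.

Finally, let $B$ be a square submatrix of $A$ that uses all the columns and is invertible over $\DQ{G}$. For almost all $i$, the matrix $B_i$ is invertible over $\DQ{G_i}$ and the nonzero entries of its inverse are stable. Choose a Conradian order on $G_i$ for which $N_i$ is convex. As in the proof of Theorem~\ref{thm:main}, Proposition~\ref{prop:splice} gives a $\Q N_i$-linear left inverse of $B_i$, and hence of $A_i$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:D})]
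Let $s_1,\dots,s_n$ generate $G_1$. The row $(s_1-1,\dots,s_n-1)$ defines maps $\delta\colon(\Q G)^n\to\Q G$ and $\delta_i\colon(\Q G_i)^n\to\Q G_i$, whose images are the augmentation ideals. By Theorem~\ref{thm:JZL} and the bound $\cd_\Q(G)\leqslant2$, the module $\ker\delta$ is finitely generated and projective. So there are an idempotent $m\times m$ matrix $E$ and a matrix $J=JE$ that maps $E(\Q G)^m$ isomorphically onto $\ker\delta$. Since $\btwo{2}(G)=0$, the matrix
\[
A=\begin{pmatrix}J\\ 1-E\end{pmatrix}
\]
is injective over $\DQ{G}$. By Proposition~\ref{prop:limit}, we can choose $i$ such that $A_i$ has a $\Q N_i$-linear left inverse and the identities $E_i^2=E_i$, $J_iE_i=J_i$ and $\delta_iJ_i=0$ hold.

The restriction of $J_i$ to $E_i(\Q G_i)^m$ then splits over $\Q N_i$, so $M=\coker J_i$ is a projective $\Q N_i$-module. Let $\alpha\colon M\to\Q G_i$ be induced by $\delta_i$. The map $\alpha\otimes_{\Q N_i}\Q$ is the map $\coker J\to\Q G$ induced by $\delta$, which is injective. By Theorem~\ref{thm:HS}, $\alpha$ is injective. Hence
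\[
0\to M\xrightarrow{\ \alpha\ }\Q G_i\to\Q\to0
\]
is a projective resolution over $\Q N_i$. It shows that $\cd_\Q(N_i)\leqslant1$ and that $\Ho_1(N_i;\Q)=\ker(\alpha\otimes_{\Q N_i}\Q)=0$. The group $N_i$ is free by Theorem~\ref{thm:swan}, and therefore trivial. So $G_i\to G$ is an isomorphism, and the same follows for all later indices.
\end{proof}

\begin{cor}\label{cor:complex}
Let $X$ be an aspherical two-complex with $\btwo{2}(\pi_1(X))=0$. Suppose that $\pi_1(X)$ is locally indicable, and that so is the fundamental group of every finite connected subcomplex of the universal cover $\widetilde X$. Then $\pi_1(X)$ is coherent.
\end{cor}
\begin{proof}
Let $H\leqslant\pi_1(X)$ be finitely generated. Then $\cd_\Q(H)\leqslant2$, and $\btwo{2}(H)=0$ by Theorem~\ref{thm:JZL}. Choose finite connected subcomplexes $Y_1\subseteq Y_2\subseteq\cdots$ of $H\backslash\widetilde X$ such that $\pi_1(Y_1)\to H$ is onto and each element of its kernel dies in some $\pi_1(Y_i)$.

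The kernel of $\pi_1(Y_i)\to H$ is the fundamental group of the preimage of $Y_i$ in $\widetilde X$. It is a direct limit of fundamental groups of finite connected subcomplexes of $\widetilde X$, so it is locally indicable. Hence $\pi_1(Y_i)$ is locally indicable.

Let $G_i$ be the image of $\pi_1(Y_1)$ in $\pi_1(Y_i)$. These groups form a sequence of epimorphisms with direct limit $H$. By Theorem~\ref{thm:D}, some $G_i\to H$ is an isomorphism. Then $H$ is a retract of the finitely presented group $\pi_1(Y_i)$, and is therefore finitely presented.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:E})]
A two-complex with non-positive immersions has locally indicable fundamental group \cite{Wis22}. Subcomplexes of $\widetilde X$ immerse in $X$, so they also have non-positive immersions. Corollary~\ref{cor:complex} therefore applies.
\end{proof}

The hypothesis on subcomplexes in Corollary~\ref{cor:complex} also holds whenever the finite subcomplexes of $\widetilde X$ collapse to graphs.

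\section{Questions}

Some condition on the quotient is needed in Theorem~\ref{thm:A}, since subgroups of finite index have full dimension. We have not been able to decide whether local indicability can be weakened.

\begin{q}
Does Theorem~\ref{thm:A} remain true for left-orderable quotients $G/N$? Does it remain true for torsion-free amenable quotients?
\end{q}

Proposition~\ref{prop:splice} applies to every left-orderable quotient. What is missing in that case is a version of Theorem~\ref{thm:stable} for orders that are not Conradian.

We also do not prove the following, which would contain Corollaries~\ref{cor:C}(2) and~\ref{cor:E}.

\begin{q}
Is every locally indicable group $G$ with $\cd_\Q(G)\leqslant2$ and $\btwo{2}(G)=0$ coherent?
\end{q}

By Theorem~\ref{thm:D}, it would be enough to show that each finitely generated group of this kind is the direct limit of a sequence of finitely presented locally indicable groups.

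\end{document}
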